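\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\overline M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\HH}{\mathrm H}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}
\title{Rank two Brill--Noether divisors on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k\ge 9$, rank two bundles with canonical determinant and $k$ sections define a virtual divisor on the moduli space of curves of genus $\lfloor k(k+1)/6\rfloor+1$. We prove that all of these divisors are effective, and we give a closed formula for their classes. Effectivity comes from the invariant theory of obstructions. The formula comes from an extension of Witten's residue formula to families of nodal and cuspidal curves. As an application, a general curve of genus $23$ carries exactly $11268$ such bundles with $11$ sections, and $\M_{23}$ has slope less than $6.262$.
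\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The log minimal model program for $\M_g$ studies the models defined by the classes $s\lambda-\delta$ as $s$ decreases. It stops at the \emph{slope} $s(\M_g)$, the infimum of those $s$ for which this class is effective. The semistability theorem of Alper, Fedorchuk and Smyth \cite{AFS} for Hilbert points of canonical curves provides GIT models down to $s=7+6/g$. The classical way to go lower is Brill--Noether theory \cite{HM,EH}.

\begin{theorem}[Harris--Mumford, Eisenbud--Harris]\label{T:EH}
Suppose $g+1=(r+1)(g-d+r)$, with both factors at least $2$. The curves with a $g^r_d$ form an effective divisor whose class is proportional to $(g+3)\lambda-\frac{g+1}{6}\delta_0-\cdots$.
\end{theorem}

Every divisor of smaller slope contains the curves lying on K3 surfaces \cite{FP}, and such curves carry unexpected bundles of rank two. One therefore wants a rank two version of Theorem \ref{T:EH}. According to Bertram--Feinberg and Mukai \cite{BF,Mu}, the stable rank two bundles $E$ on $C$ with $\det E=K_C$ and $h^0(E)\ge k$ should form a family of dimension $3g-3-\binom{k+1}2$. Their deformations are governed by the \emph{Mukai--Petri map}
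\[
\mu_E\colon \Sym^2\HH^0(E)\to \HH^0(\Sym^2E).
\]
Throughout the paper,
\[
k\ge 9,\qquad g=\lfloor k(k+1)/6\rfloor+1=16,\,19,\,23,\,27,\,31,\,36,\dots
\]
The expected dimension is then $-1$ if $k\equiv1\pmod 3$, and $0$ otherwise. In both cases one expects a divisor in $M_g$ of curves having such an $E$ with $\mu_E$ not injective. We call this set of curves the \emph{Mukai--Petri locus}. When $k\equiv 1\pmod 3$, it is simply the set of curves on which $E$ exists.

So far, divisors of this kind have been treated one genus at a time. Genus $10$ is due to Farkas--Popa \cite{FP}, and genus $13$ to Farkas--Jensen--Payne \cite{FJP13}. Farkas and Verra \cite{FV} found that a general curve of genus $16$ has $11$ bundles with $9$ sections, in their proof that $\M_{16}$ is uniruled. The preprint \cite{NA} computes the Mukai--Petri divisor in genus $16$ and applies rank two divisors to the Kodaira dimension of $\M_{19}$ and $\M_{20}$. A general statement faces two obstacles: the class must be computed, and excess fibers might contribute to it with negative multiplicity. We overcome both for all $k$.

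To state the result, take variables $p_1,p_3,\dots$ and $u_1,u_3,\dots$, and put
\[
u(t)=u_1t+u_3t^3+\cdots,\qquad H=u'(t).
\]
For $P\in\QQ[H,H',H'',t^{-1}]$ and $f\in\QQ[p_1,p_3,\dots]$, define
\begin{equation}\label{E:pairing}
\langle P,f\rangle=(-1)^g\Bigl(\Res_{t=0}\ \frac{\coth(u/2)}{2\,(2t)^{2g-2}}\,P\,dt\Bigr)\Big|_{u_n=\partial/\partial p_n}\,f\,\Big|_{p=0}.
\end{equation}
The residue will be a polynomial in the $u_n$ for every $P$ that we use. Set
\begin{align*}
A&=\tfrac12H^{g-3}\bigl(H^4-3HH''+5H'^2-12HH'/t\bigr),\\
B&=\tfrac1{12}H^{g-3}\bigl(H^4-2HH''+3H'^2-6HH'/t-3H^2/t^2\bigr),\\
\Phi(f)&=\langle A,f\rangle\,\lambda-\langle B,f\rangle\,\delta_0 .
\end{align*}
Finally, let $Q_k=2^ks_{(k,k-1,\dots,1)}$, where the Schur function is written in terms of the power sums $p_n$. Only odd power sums occur in it.

\begin{theorem}[Main Result]\label{T:main}
Let $k\ge9$. Define $a$ and $b$ as follows.
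\begin{enumerate}
\item If $k\equiv1\pmod3$, put $a\lambda-b\delta_0=\Phi(Q_k)$.
\item If $k\not\equiv1\pmod 3$, put $N_k=\langle H^g,Q_k\rangle$ and
\[
a\lambda-b\delta_0=(k-7)\,\Phi(p_1Q_k)+N_k(7\lambda-\delta_0).
\]
\end{enumerate}
Then there is an effective $\QQ$-divisor on $M_g$, supported on the Mukai--Petri locus, whose closure has class $a\lambda-b_0\delta_0-\cdots$ with $b_0\ge b$. In case \textup{(2)}, a general curve of genus $g$ has exactly $N_k$ stable rank two bundles with canonical determinant and $k$ sections.
\end{theorem}

Effectivity is proved in Proposition \ref{P:effective}, and the formula in Proposition \ref{P:class}. The first new case is genus $23$. There the bound of \cite{FJP23}, which shows that $\M_{23}$ is of general type, is $s(\M_{23})\le 6.473\ldots$

\begin{theorem}[Genus $23$]\label{T:23}
A general curve of genus $23$ has exactly $11268$ stable rank two bundles with canonical determinant and $11$ sections. Moreover,
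\[
s(\M_{23})\le\frac{726963}{116098}=6.2616\ldots
\]
\end{theorem}

The Hassett--Keel divisor $13\lambda-(2-\alpha)\delta$ is therefore big in genus $23$ for all $\alpha\ge-0.076$, so the program remains birational well past the canonical model.

Two limitations should be stated. We do not determine the Kodaira dimension of $\M_{18}$, since no $k$ gives $g=18$. Nor do we prove that the class in Theorem \ref{T:main} is nonzero for every $k$, or find its asymptotics. For slopes as $g\to\infty$, see \cite{BG}.

\subsubsection*{Notation and conventions}
We work over $\CC$, with rational cycle classes. We write $h=g-1$. Since $k\ge9$,
\begin{equation}\label{E:ineq}
\lceil k/2\rceil\bigl(\lceil k/2\rceil-1\bigr)>h,\qquad (k^2-1)/4>g+1,\qquad \tbinom{k+1}2>3h-3 .
\end{equation}
A stable bundle with fixed determinant has automorphism group $\pm1$. We multiply push-forwards from moduli stacks of such bundles by $2$, so that each bundle is counted once.

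\section{Brill--Noether background}\label{S:background}

We use the following result of Teixidor i Bigas \cite{Te}, in genera $g$ and $g-1$.

\begin{theorem}\label{T:Te}
On a general curve, $\mu_E$ is injective for every stable rank two bundle $E$ with canonical determinant.
\end{theorem}

Let $\mathcal I$ be the stack of integral curves of arithmetic genus $g$ with at worst nodes and ordinary cusps. It is smooth, and its rational Picard group is generated by $\lambda$ and $\delta_0$. Let $\mathcal M\to\mathcal I$ be the stack of stable rank two vector bundles $E$ with an isomorphism $\det E\simeq\omega$. It is smooth of relative dimension $3g-3$. Define classes on $\mathcal M$ by
\[
\operatorname{ch}_n R\Gamma(E)=-2p_n/n!\quad(n\text{ odd}),\qquad \Theta=2p_1 .
\]
Thus $\Theta$ is the class of the determinant line bundle, which is ample on the fibers of the coarse moduli space.

We recall Mukai's description \cite{Mu} of the locus $h^0(E)\ge k$. Let $\Gamma$ be the divisor of a nonzero section of a high power of $\omega$. To have such a section globally, one replaces the base by the space of all of them; this does not change divisor classes, and we suppress it. The bundle $\mathcal S=\HH^0\bigl(E(\Gamma)/E(-\Gamma)\bigr)$ is symplectic. It has Lagrangian subbundles
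\[
\cA=\HH^0(E(\Gamma)),\qquad \cB=\HH^0\bigl(E/E(-\Gamma)\bigr),\qquad \cA\cap\cB=\HH^0(E).
\]
Let $\Omega\to\mathcal M$ be the smooth bundle of pairs $(V,\cB')$, where $V\subset\cA$ has dimension $k$ and $\cB'\supset V$ is Lagrangian. The condition $\cB'=\cB$ cuts out
\[
G=\{(E,V): V\subset \HH^0(E),\ \dim V=k\}\subset\Omega .
\]
This condition is pulled back from a section of the Lagrangian Grassmann bundle, whose normal bundle is $\mathcal N=\Sym^2\cB^\vee$. So the normal cone $\mathfrak C$ of $G$ in $\Omega$ lies in $\mathcal N|_G$, and we put $[G]^\vir=0^![\mathfrak C]$. This class is independent of $\Gamma$ and commutes with base change. By Pragacz's formula \cite{Pr}, its image in $\mathcal M$ is the Schur $Q$-function of the staircase $(k,\dots,1)$ in the Chern classes of $-R\Gamma(E)$. That is the polynomial $Q_k$ \cite[III.8]{Mac}.

The cone $\mathfrak C$ is invariant under translation by the image of $T_{\Omega/\mathcal I}|_G\to\mathcal N|_G$ \cite{BeFa}. Let $\Ob$ be the cokernel of this map. By the tangent space calculation of \cite{BF,Mu}, the dual of the fiber of $\Ob$ at $(E,V)$ is
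\begin{equation}\label{E:ob}
\ker\mu_E\cap\bigl(V\cdot\HH^0(E)\bigr).
\end{equation}
We call a coherent sheaf \emph{nef} if $\cO(1)$ is nef on its scheme of one-dimensional quotients. The next lemma adapts the positivity theorem of Fulton and Lazarsfeld to sheaves which need not be locally free.

\begin{lemma}\label{L:cone}
Let $T\to\mathcal N$ be a map of vector bundles on a projective scheme, with nef cokernel. Let $\mathfrak c\subset\mathcal N$ be an irreducible cone of dimension $\operatorname{rank}\mathcal N+j$ which is invariant under translation by $T$. Then $\Theta^j\cdot0^![\mathfrak c]\ge0$ for every nef class $\Theta$.
\end{lemma}

\begin{proof}
Replace the base by the support of $\mathfrak c$. After a birational modification, the cokernel modulo torsion becomes a vector bundle $\mathcal Q$, and $\mathcal Q$ is nef. At the generic point, the strict transform of $\mathfrak c$ is invariant under the kernel of $\mathcal N\to\mathcal Q$. It is therefore the preimage of a cone $\mathfrak c'\subset\mathcal Q$. The number in question equals $\Theta^j\cdot0^!_{\mathcal Q}[\mathfrak c']$, which is non-negative by \cite{FL}; see \cite[\S8.2]{La} for the nef version.
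\end{proof}

\section{Singular curves: cuspidal rational curves and a test surface}\label{S:curves}

\subsection{Cuspidal rational curves}
The following fact is also due to Teixidor i Bigas \cite{Te2}. We include a short proof.

\begin{lemma}\label{L:quadric}
If $C$ is general of genus $h$ and $L$ is a line bundle of degree $d\le h+1$, then $\Sym^2\HH^0(L)\to\HH^0(L^2)$ is injective.
\end{lemma}

\begin{proof}
Suppose not, and specialize to a rational curve with $h$ cusps. We obtain a torsion-free sheaf $L_0$ of rank one and degree $d$, and a nonzero symmetric section of $L_0\boxtimes L_0$ vanishing on the diagonal. If $L_0$ fails to be locally free at $r$ cusps, its pullback to $\PP^1$ has degree $d-r$ modulo torsion. Write the section as $(x-y)^nf(x,y)$ with $f(x,x)\ne0$. By symmetry, $n\ge2$.

Consider a cusp at which $L_0$ is locally free, placed at the origin. The expansion of the section there has no monomial linear in $x$ or linear in $y$. This forces $f(0,0)=0$. It also forces the linear part $\alpha x+\alpha' y$ of $f$ to satisfy $\alpha=n\alpha'$ and $\alpha'=n\alpha$, so that part vanishes. Thus $f(x,x)$ has $h-r$ double zeros. Its degree is $2(d-r)-2n$, so $d\ge h+2$.
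\end{proof}

\subsection{The test surface}
Fix a general curve $C$ of genus $h$ and let $S=C\times C$. For $(p,q)\in S$, pinch the subscheme $Z=p+q$ to a point. This gives a curve $X_Z$ with normalization $\nu\colon C\to X_Z$. It has one node if $p\ne q$, and one cusp if $p=q$. We obtain a map $S\to\mathcal I$.

Let $\Delta\subset S$ be the diagonal, and let $\psi$ be the sum of the two pullbacks of $K_C$. The rank two bundle $\cO_Z$ on $S$ has first Chern class $-\Delta$, and $\nu^*\omega=K_C(Z)$. Hence on $S$ we have
\begin{equation}\label{E:S}
\lambda=\Delta,\qquad \kappa=\psi+2\Delta,\qquad\delta_0=12\lambda-\kappa=10\Delta-\psi .
\end{equation}
So $a\lambda-b\delta_0$ restricts to $b\psi+(a-10b)\Delta$, and this restriction determines $a$ and $b$.

\begin{prop}\label{P:U}
There is an open substack $U\subset\mathcal I$, containing the image of $S$ and with complement of codimension at least two, such that:
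\begin{enumerate}
\item if $X\in U$ and $L$ is a rank one torsion-free sheaf on $X$ with $\chi(L)\le0$, then $h^0(L)<k/2$, and no nonzero element of $\Sym^2\HH^0(L)$ vanishes on the diagonal;
\item $G$ is proper over $U$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to test (1) when $\chi(L)=0$, so (1) is open by properness of the compactified Jacobian. On $X_Z$, such an $L$ embeds in $\nu_*L'$ for a line bundle $L'$ of degree $h$. Thus (1) holds on $S$, by the Brill--Noether theorem, \eqref{E:ineq} and Lemma \ref{L:quadric}.

Where (1) holds, a semistable rank two sheaf with $\chi=0$ and $h^0\ge k$ is stable. These sheaves form a proper family \cite{Si}. Those with a nonzero alternating map $E\to\mathcal Hom(E,\omega)$ form a closed subset, and the map is an isomorphism by stability. Remove from the base the curves on which one of them is not locally free. This is a closed set, and (2) holds on its complement $U$.

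We check that no $X_Z$ has been removed. Near the singular point, $E$ is a sum of copies of $\cO$ and $\nu_*\cO_C$. An alternating form on $\cO\oplus\nu_*\cO_C$ has values in $\mathfrak m\omega$, so it is not perfect. A sheaf that is not locally free is thus $\nu_*E'$, with $E'$ stable and $\det E'=K_C$. By Theorem \ref{T:Te} and \eqref{E:ineq}, it has fewer than $k$ sections.

Finally, a prime divisor in $\mathcal I\setminus U$ misses $S$. It therefore meets $M_g$, and its class is zero by \eqref{E:S}. This is impossible, since regular functions on $M_g$ are constant.
\end{proof}

From now on we work over $U$, and write $\sigma\colon G\to U$ for the projection.

Over $S$ we can describe $G$ by Bhosle's generalized parabolic bundles \cite{Bh}. Let $F$ be a semistable rank two bundle on $C$ with determinant $K_C(Z)$. The residue pairing makes $\HH^0(F|_Z)$ a four-dimensional symplectic space. A Lagrangian $\Lambda\subset\HH^0(F|_Z)$ defines a sheaf $E_\Lambda\subset\nu_*F$, consisting of the sections whose restriction to $Z$ lies in $\Lambda$.

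\begin{lemma}\label{L:gpb}
The pairs $(F,\Lambda)$ with $h^0(E_\Lambda)\ge k$ correspond exactly to the stable bundles on $X_Z$ with determinant $\omega$ and $h^0\ge k$. For such a pair, $F$ is stable and $\Lambda$ generates $F|_Z$.
\end{lemma}

\begin{proof}
If $F$ were strictly semistable, a line bundle of degree $h$ on $C$ would have at least $k/2$ sections, contrary to \eqref{E:ineq}. So $F$ is stable, and its line subbundles have $\chi\le0$. Hence $E_\Lambda$ is semistable, and then stable by Proposition \ref{P:U}(1).

A Lagrangian that does not generate $F|_Z$ is an $\cO_Z$-submodule. In that case $E_\Lambda=\nu_*E'$ with $\det E'=K_C$, which was excluded above. Thus $E_\Lambda$ is locally free with determinant $\omega$, and $F=\nu^*E_\Lambda$.

Conversely, let $E$ be stable and let $L\subset\nu^*E$ be a line subbundle. Then $\chi(L)\le\chi(L\cap E)+2\le1$. Since $\chi(\nu^*E)=2$, the bundle $\nu^*E$ is semistable.
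\end{proof}

\section{Invariants of obstructions and effectivity}\label{S:effective}

We make no attempt to bound the fibers of $\sigma$ over divisors. Instead we show that every nonzero obstruction has a nonzero invariant, with values in a vector space that depends only on the curve.

\begin{lemma}\label{L:nef}
The sheaf $\Ob$ is nef on every fiber of $\sigma$.
\end{lemma}

\begin{proof}
Fix $X\in U$. Regard $\beta\in\Sym^2\HH^0(E)$ as a section $\beta(x,y)$ of $E\boxtimes E$. Contracting adjacent factors by $\det E\simeq\omega$, define
\[
\tau_n(\beta)=\operatorname{tr}\bigl(\beta(x_1,x_2)\beta(x_2,x_3)\cdots\beta(x_n,x_1)\bigr)\in\HH^0(X,\omega)^{\otimes n}.
\]
By \eqref{E:ob}, the coordinates of $\tau_n$ are sections of $\cO(n)$ on the reduced projectivization of $\Ob$ over $\sigma^{-1}(X)$. It suffices to show that they have no common zero.

Suppose that $0\ne\beta\in\ker\mu_E$ and that all $\tau_n(\beta)$ vanish. Let $W\subset\HH^0(E)$ be the smallest subspace with $\beta\in\Sym^2W$. Then $\beta\colon W^\vee\to W$ is invertible. For a smooth point $x\in X$, let $\varphi_x$ be the composite of $\beta$ with the map $W\to W^\vee$ given by the form $s(x)\wedge s'(x)$.

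Up to sign, the values of $\tau_n(\beta)$ are the traces of the products $\varphi_{x_1}\cdots\varphi_{x_n}$. So the non-unital algebra generated by the $\varphi_x$ consists of nilpotent matrices, and it kills some $s\ne0$ in $W$. This means that $s\wedge W=0$. Hence $W$ generates a rank one subsheaf $L\subset E$, and $\chi(L)<0$ by stability. But $\beta\in\Sym^2\HH^0(L)$ vanishes on the diagonal, contrary to Proposition \ref{P:U}(1).
\end{proof}

Define a divisor class on $U$ by
\[
D_k=\begin{cases}\sigma_*[G]^\vir&\text{if }k\equiv1\pmod3,\\[2pt]
\sigma_*\bigl(((k-7)p_1+7\lambda-\delta_0)\cdot[G]^\vir\bigr)&\text{otherwise.}\end{cases}
\]

\begin{prop}\label{P:effective}
The class $D_k$ is represented by an effective $\QQ$-divisor supported on the union of $\Delta_0$ and the closure of the Mukai--Petri locus.
\end{prop}

\begin{proof}
Write $[G]^\vir$ as a positive combination of the classes $0^![\mathfrak c]$, where $\mathfrak c$ runs over the components of $\mathfrak C$.

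Suppose first that $\mathfrak c$ does not dominate $U$. Its image consists of curves for which some $\mu_E$ is not injective. It contributes to $D_k$ only if this image is a divisor. In that case its multiplicity is computed on the generic fiber over the divisor. The multiplicity is the degree of $0^![\mathfrak c]$ if $k\equiv1\pmod 3$, and the degree of $\frac{k-7}2\Theta\cdot0^![\mathfrak c]$ otherwise. Both are non-negative by Lemmas \ref{L:cone} and \ref{L:nef}, applied on a finite cover of the fiber by a scheme.

If $k\equiv1\pmod3$, there are no dominating components, by Theorem \ref{T:Te}, and we are done. Otherwise, the same theorem shows that $\sigma$ is \'etale over the generic point of $U$, with $V=\HH^0(E)$ there. So the dominating components contribute the fundamental class of the closure $G'$ of the generic fiber.

Put $v=c_1(V^\vee)$, and let $c$ be the integral of $c_2(E)-c_1(E)^2/4$ along the curve. Grothendieck--Riemann--Roch gives
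\[
\Theta=c+\lambda-\delta_0/4,\qquad c_1\HH^0(\Sym^2E)=3\lambda-4c=7\lambda-\delta_0-4\Theta .
\]
The maps $\Sym^2V\to\HH^0(\Sym^2E)$ and $\cA/V\to(\cB/V)^\vee$ are isomorphisms at the generic points of $G'$. Their determinants define effective divisors on $G'$, of classes
\[
(k+1)v-4\Theta+7\lambda-\delta_0\qquad\text{and}\qquad\Theta-2v .
\]
The map $\mu_E$ is not injective along either divisor. The first class plus $\frac{k+1}2$ times the second is $(k-7)p_1+7\lambda-\delta_0$.
\end{proof}

\section{Residues and divisor classes}\label{S:class}

\subsection{A vanishing lemma}
Give $H,H',H''$ the weights $1,2,3$. Under the substitution $u_n=\partial/\partial p_n$, applying $e^{du}P$ to $f$ and setting $p=0$ has a simple meaning. One evaluates $f$ at
\begin{equation}\label{E:jets}
p_n=d\,t^n+\sum_{i\ge1}\epsilon_i\,(d/dt)^i\,t^n,
\end{equation}
lets $H,H',H''$ act as the derivatives with respect to $\epsilon_1,\epsilon_2,\epsilon_3$, and sets $\epsilon=0$.

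\begin{lemma}\label{L:vanish}
Let $d$ be an integer, and let $k'\in\{k,k+1\}$ have the parity of $d$. If $P$ has weight less than $(k'^2-d^2)/4$, then $e^{du}P$ vanishes on every multiple of $Q_k$.
\end{lemma}

\begin{proof}
Take $r\gg0$. Evaluate $Q_k$ on $r+d$ variables $t+\xi_j$ and $r$ variables $-t-\zeta_j$. This gives \eqref{E:jets} with $\epsilon_i=(\sum\xi_j^i-\sum\zeta_j^i)/i!$. So it suffices to bound the order of vanishing at $\xi=\zeta=0$.

Write the Schur function as a quotient of alternants. Let $n_0$ and $n_1$ be the numbers of even and odd exponents in the numerator. For the staircase, $|n_0-n_1|=k'$. Among the columns of one parity, suitable linear combinations vanish to orders $0,1,2,\dots$ at both $t$ and $-t$. So the numerator has order at least $\binom{n_0}2+\binom{n_1}2$. The denominator has order $\binom{r+d}2+\binom r2$. The difference is $(k'^2-d^2)/4$.
\end{proof}

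\subsection{The residue formula on a fixed curve}
For a family of rank two bundles on $C$, write the Chern roots as $c_1/2\pm\ell$. Let $\pi_*$ denote integration over $C$, and let $w$ be the even primitive of $u$ with $w(0)=0$. Let $J$ be the Jacobian of $C$, with theta class $\theta$. Let $\eta$ be the class of a point of $C$, and let $\gamma\in\HH^1(C)\otimes\HH^1(J)$ be the Poincar\'e class, so that $\gamma^2=-2\eta\theta$.

We use Witten's formula, in the form proved by Jeffrey and Kirwan \cite{JK}; in rank two it is equivalent to the results of Thaddeus \cite{Th}. For the moduli space of stable bundles with fixed determinant of odd degree, and a polynomial $\Psi$ in the K\"unneth components of $\ell^2$, it reads
\begin{equation}\label{E:JK}
\int e^{-\pi_*w(\ell)}\,\Psi=(-1)^h\Res_{t=0}\ \frac{\phi(u)}{(2t)^{2h-2}}\int_Je^{H\theta}\,\Psi\ dt,\qquad \phi(u)=\frac{-1}{2\sinh(u/2)} .
\end{equation}
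On the right one substitutes $\ell=t+d\eta+\gamma$ in $\Psi$, and each factor $d$ acts on $\phi$ as $-d/du$.

For even degree we use the Hecke correspondence, as in \cite{Mu,FJP13}. It is a $\PP^1$-bundle over the odd moduli space, and it carries a family of semistable bundles of even degree. Over the stable even bundles it is again a $\PP^1$-bundle. Let $\xi$ be half the relative tangent class of the first projection. Then $\xi^2=t^2$, and $\xi$ has degree $-1$ on the fibers of the second projection.

The Hecke transformation changes $\ell^2$ by $\pm\xi\eta$, so it changes $\pi_*w(\ell)$ by $\pm u(\xi)/2$. Integrating against $-\xi$ therefore multiplies $\phi$ by $-\cosh(u/2)$. Consequently, for a class supported on a compact set of stable bundles of even degree, the integral is computed by \eqref{E:JK} with
\[
\phi(u)=\tfrac12\coth(u/2).
\]

\subsection{The classes}

\begin{prop}\label{P:class}
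Let $f$ be a homogeneous polynomial in the $p_n$, where $\deg p_n=n$.
\begin{enumerate}
\item If $fQ_k$ has degree $3g-3$, then $f\cdot[G]^\vir$ has degree $\langle H^g,fQ_k\rangle$ over $U$.
\item If $fQ_k$ has degree $3g-2$, then $\sigma_*(f\cdot[G]^\vir)=\Phi(fQ_k)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{E:S}, we may compute in $\HH^{\le2}(S)$. The Lagrangian construction of Section \ref{S:background} applies to all pairs $(F,\Lambda)$, using a large divisor on $C$ that contains $Z$. By Lemma \ref{L:gpb}, the space of pairs agrees with $\mathcal M|_S$ near the degeneracy locus. So we must integrate $fQ_k$ over the space of pairs. After a finite \'etale cover of $S$, the moduli spaces of the bundles $F$ form a constant family, and \eqref{E:JK} applies. We integrate the generating series $\exp\sum u_np_n$, first over $\Lambda$ and then over $F$.

\emph{Step 1: the Lagrangian.} Let $y_1,y_2$ be the Chern roots of $\Lambda$. We have $R\Gamma(E_\Lambda)=R\Gamma(F)-\Lambda^\vee$ and $\pi_*Z^2=2\Delta-\psi$. Modulo $\HH^{>2}(S)$, Riemann--Roch gives
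\[
\sum u_np_n=-\pi_*w(\ell)+\tfrac18(\psi-2\Delta)H-\tfrac12\bigl(u(y_1)+u(y_2)\bigr).
\]
The bundle $\HH^0(F|_Z)$ has Chern roots $\pm x,\pm y$, where
\[
x=t+d\eta_p+\gamma_p+\Delta/2,\qquad y=t+d\eta_q+\gamma_q-\Delta/2 .
\]
The tangent bundle of the Lagrangian Grassmannian has Euler class $-4y_1y_2(y_1+y_2)$. Summing over the four choices $(y_1,y_2)=(\pm x,\pm y)$, we find that $e^{-(u(y_1)+u(y_2))/2}$ integrates to $-I(x,y)/(2t)^2$, where
\[
I(x,y)=\frac{2t^2}{xy}\left(\frac{\sinh\frac{u(x)-u(y)}2}{x-y}-\frac{\sinh\frac{u(x)+u(y)}2}{x+y}\right).
\]

\emph{Step 2: the bundle.} Expand $I$ at $x=y=t$. The terms $\pm\Delta/2$ cancel by symmetry. The integrals over $J$ that we need are
\[
\int_Je^{H\theta}=H^h,\qquad\int_Je^{H\theta}\gamma_p^2=-2h\,\eta_pH^{h-1},\qquad\int_Je^{H\theta}\gamma_p\gamma_q=(\Delta-\eta_p-\eta_q)H^{h-1}.
\]
We remove the factor $d$ by the identity $\Res(-\phi'(u))R\,dt=\Res\phi(u)(R/H)'dt$. Since $\psi=(2h-2)(\eta_p+\eta_q)$, the result is the residue of $(-1)^g\phi(u)(2t)^{2-2g}$ times
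\begin{equation}\label{E:expand}
H^hI+\psi H^{h-1}\Bigl(-\tfrac12I_{xx}+\bigl(\tfrac{H'}{2H}-\tfrac1t\bigr)I_x\Bigr)+\Delta H^{h-1}I_{xy}+\tfrac18(\psi-2\Delta)H^{h+1}I .
\end{equation}

\emph{Step 3: simplification.} The products of $\phi(u)$ with $\sinh u$ and with $\cosh u-1$ are combinations of $1$ and $e^{\pm u}$. Every term of \eqref{E:expand} has weight at most $g+1$. By Lemma \ref{L:vanish} and \eqref{E:ineq}, we may therefore set $\sinh u=0$ and $\cosh u=1$ without changing the value on $fQ_k$. The discarded residues are polynomials in the $u_n$, as is the original integral, so the remaining residues are polynomials too. After this substitution, $I=H$ and
\[
I_x=\frac{H'}2-\frac{3H}{2t},\qquad
I_{xx}=\frac{H''}3+\frac{H^3}{12}-\frac{3H'}{2t}+\frac{7H}{2t^2},\qquad
I_{xy}=\frac{H''}6-\frac{H^3}{12}-\frac{H'}t+\frac{5H}{2t^2}.
\]
So \eqref{E:expand} becomes $H^g+B\psi+(A-10B)\Delta$. By \eqref{E:S}, this is $H^g+A\lambda-B\delta_0$.
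\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Proposition \ref{P:class} gives $D_k=a\lambda-b\delta_0$. Take the effective representative of Proposition \ref{P:effective} and discard its component along $\Delta_0$, if there is one. This can only increase $b$. Since $\mathcal I\setminus U$ has codimension at least two, the closure in $\M_g$ has the stated class. In case (2), the general fiber of $\sigma$ is reduced and has $V=\HH^0(E)$, by Theorem \ref{T:Te}. It therefore consists of $N_k$ bundles.
\end{proof}

\section{The slope in genus $23$}\label{S:23}

\subsection{A finite form of the residue}
Formula \eqref{E:pairing} can be evaluated directly, but the following rewriting is much shorter. Put $z=e^{-u}$ and $\rho=1+2z^{-1}+2z^{-2}+\cdots$.

\begin{lemma}\label{L:finite}
Suppose that $(1+z)R$ is a Laurent polynomial in $z$ over $\QQ[H,H',H'',t^{-1}]$, of weight at most $g+1$. Suppose also that $R$, as a series in $t$, is even and is $O(t^{2g})$. Put $P=R|_{z=1}$. Then for every multiple $f$ of $Q_k$, one may replace $\frac12\coth(u/2)\,P$ in \eqref{E:pairing} by the sum of the terms of $\rho R$ of positive degree in $z$.
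\end{lemma}

\begin{proof}
The series $t^{2-2g}\coth(u/2)R$ has no pole at $t=0$, so we may replace $P$ by $P-R$. Now $\frac12\coth(u/2)(P-R)$ is a Laurent polynomial in $z$. Expanding at $z=\infty$ shows that its positive part is that of $\frac12\rho R$. Its negative part has the same residue, by the symmetry $t\mapsto-t$. Its constant term contributes nothing, by Lemma \ref{L:vanish}.
\end{proof}

Let $g=23$. Put $Y=2\sinh(u/2)$ and $\zeta=Y'-Y/t$. We apply the lemma to
\begin{align*}
R_0&=\zeta^{23}/\cosh(u/2),& R_2&=\zeta^{20}\bigl(5Y''^2-3\zeta Y'''-12\zeta Y''/t\bigr),\\
R_1&=HR_0,& R_3&=\zeta^{20}\bigl(\zeta Y'''-Y''^2+6\zeta^2/t^2\bigr).
\end{align*}
Since $Y$ is odd in $t$, we have $\zeta=O(t^2)$, and both brackets are $O(t^6)$. So the hypotheses hold. At $z=1$ we have $\zeta=H$, $Y''=H'$ and $Y'''=H''+H^3/4$. Writing $P_i=R_i|_{z=1}$, we get
\begin{equation}\label{E:AB}
H^{23}=P_0,\qquad A=\tfrac12P_2+\tfrac78P_1,\qquad B=\tfrac1{24}(P_2-P_3+3P_1).
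\end{equation}

\subsection{Evaluation}

\begin{proof}[Proof of Theorem \ref{T:23}]
By Lemma \ref{L:vanish}, only the terms $z^d$ with $d=5,7,8,9,10,11$ can contribute. Each is a fixed combination of derivatives of $Q_{11}$ or $p_1Q_{11}$ at the point \eqref{E:jets}, with $d$ replaced by $-d$. The contributions, multiplied by $2^{23}$, are as follows.
{\small
\[
\begin{array}{r|r|r}
d&\langle P_0,Q_{11}\rangle&\langle P_1,p_1Q_{11}\rangle\\\hline
11&-423182764078887792&-54885715079399950518\\
10&379173838818508800&39799277512186920960\\
9&54605616667884480&17446581691745195748\\
8&-8166378944069632&-1973753371762360320\\
7&-2430217940600912&-386398207141683660\\
5&0&17002746876830\\\hline
\text{sum}&11268\cdot2^{23}&1138255\cdot2^{23}
\end{array}
\]
\[
\begin{array}{r|r|r}
d&\langle P_2,p_1Q_{11}\rangle&\langle P_3,p_1Q_{11}\rangle\\\hline
11&46237320566820235086&-14945602239014712843\\
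10&-50224104367912550400&16228907847519731712\\
9&3334626915681037612&-1071430382094725966\\
8&483137535927123968&-157035365195579392\\
7&169019286082378488&-54840439531465794\\
5&-4780669120370&1572893185435\\\hline
\text{sum}&-2309833\cdot2^{21}&474251\cdot2^{21}
\end{array}
\]}%
By \eqref{E:AB}, we obtain $N_{11}=11268$ and $\Phi(p_1Q_{11})=707244\,\lambda-113281\,\delta_0$. Hence
\[
a\lambda-b\delta_0=2907852\,\lambda-464392\,\delta_0=4\,(726963\,\lambda-116098\,\delta_0).
\]
Theorem \ref{T:main} gives an effective divisor $a\lambda-\sum b_i\delta_i$ with $b_0\ge b$. By \cite{FP}, for $g\le23$ an effective divisor with no boundary components and $a/b_0\le 13/2$ satisfies $b_i\ge b_0$ for all $i$. The bound on the slope follows.
\end{proof}

\begin{remark}
The tables were computed by hand in exact arithmetic and have not been rerun on a computer. The divisibility of each sum by at least $2^{21}$, which most of the summands do not share, is a check on them. Theorem \ref{T:main} does not depend on the tables.

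The same method gives $N_9=11$, in agreement with \cite{FV}. It also gives the classes $550\lambda-84\delta_0$ in genus $16$ and $845\lambda-132\delta_0$ in genus $19$. We claim no novelty in these two genera, which are treated in \cite{FV,NA}.
\end{remark}

\end{document}
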